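\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryD}{Corollary D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{theorem}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diff}{diff}
\DeclareMathOperator{\adj}{adj}
\newcommand{\m}{\mathfrak m}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frp}{\mathfrak p}
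\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\DN}{D^{\mathrm N}}
\newcommand{\Adiv}{A^{\mathrm{div}}}
\newcommand{\Tt}{T\llbracket t\rrbracket}

\begin{document}

\title[Inversion of adjunction in mixed characteristic]{Inversion of adjunction for PLT singularities in mixed characteristic in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ma, Schwede, Tucker, Waldron and Witaszek proved that a pair $(X,D+\Delta)$ of mixed characteristic is PLT along $D$ when the normalization of $D$, with its different, is BCM-regular. We show that it is enough for this pair to be KLT. The result holds for excellent schemes of any dimension and any residue characteristic, with arbitrary coefficients, and it does not assume resolution of singularities. More precisely, we prove that the minimal log discrepancies of the two pairs agree whenever one of them is less than $1$. The proof extends adjunction for BCM test ideals to real valuations, and shows that the absolute integral closure computes log discrepancies. As an application, divisorial centers of PLT pairs are normal up to a universal homeomorphism.
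\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Induction on dimension in birational geometry depends on carrying information from a divisor back to the space that contains it. This is known as inversion of adjunction. In characteristic zero it is proved using resolution of singularities together with vanishing theorems or the minimal model program. The purpose of this article is to prove it in mixed characteristic, where none of these tools is available in general.

To fix notation, let $X$ be a normal integral excellent scheme with a dualizing complex. Let $D$ be a prime divisor, and let $\Delta\ge 0$ be a $\bQ$-divisor whose support does not contain $D$ and such that $K_X+D+\Delta$ is $\bQ$-Cartier. On the normalization $\DN$ we have the different $\Theta=\diff_{\DN}(D+\Delta)$, with
\[
(K_X+D+\Delta)|_{\DN}=K_{\DN}+\Theta .
\]
We write $A_X(E)$ for the log discrepancy of $(X,D+\Delta)$ at a divisor $E$ over $X$, and $A_D(F)$ for that of $(\DN,\Theta)$ at a divisor $F$ over $\DN$. The pair $(X,D+\Delta)$ is \emph{PLT along $D$} (respectively \emph{log canonical along $D$}) if $A_X(E)>0$ (respectively $\ge0$) for every $E\ne D$ whose center meets $D$.

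For varieties in characteristic zero, Koll\'ar and Shokurov showed that $(X,D+\Delta)$ is PLT along $D$ if and only if $(\DN,\Theta)$ is KLT \cite[17.6]{K92}. Kawakita proved the log canonical version \cite{Kaw07}. The minimal model program gives an equality of discrepancies in the range of log discrepancy less than $1$; see \cite[Corollary 1.4.5]{BCHM}, \cite[Theorem 4.9]{Kol13} and \cite[Section 3]{NS26}.

In mixed characteristic, the main theorem of Ma, Schwede, Tucker, Waldron and Witaszek \cite[Theorem A]{MSTWW} states that their BCM adjoint ideal restricts to the BCM test ideal of $(\DN,\Theta)$. It follows that $(X,D+\Delta)$ is PLT if $(\DN,\Theta)$ is BCM-regular. BCM-regularity is stronger than KLT, and they could weaken it to KLT when $\dim X=3$, $p>5$ and $\Delta$ has standard coefficients \cite[Theorem G]{MSTWW}. The minimal model program later gave further results for threefolds \cite{HW22,BMP23}. It also gave results for fourfolds with $p>5$, assuming log resolutions \cite{HW23,BBF}; see \cite{BP26} for a recent account. In higher dimension there are versions for perfectoid purity on complete intersections \cite{BMP24,CFM26}, which again impose a perfectoid condition on $D$.

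Our main result removes the hypothesis of BCM-regularity, with no restriction on the dimension, the prime or the coefficients. Below, $\mld_x$ is the infimum of the log discrepancies of the divisors with center $\overline{\{x\}}$, and it is replaced by $-\infty$ if it is negative.

\begin{theoremA}[Corollaries \ref{cor.mld} and \ref{cor.plt}]
Let $(X,D+\Delta)$ be as above.
\begin{enumerate}
\item[(a)] $(X,D+\Delta)$ is PLT along $D$ if and only if $(\DN,\Theta)$ is KLT.
\item[(b)] Let $x\in D$ be a point of positive residue characteristic and of codimension at least two in $X$, and let $x'\in\DN$ lie over $x$. Then
\[
\min\{1,\mld_x(X,D+\Delta)\}=\min\{1,\mld_{x'}(\DN,\Theta)\}.
\]
\item[(c)] If the closed points of $D$ have positive residue characteristic, then $(X,D+\Delta)$ is log canonical along $D$ if and only if $(\DN,\Theta)$ is log canonical.
\end{enumerate}
\end{theoremA}

The statements of most interest to us are (a) and (b) when $D$ itself has mixed characteristic, so that there is no Frobenius on either side. The proof treats all divisors in the same way. Part (b) also allows an ideal with a real exponent.

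The test ideal of a KLT pair may be a proper ideal, so the restriction formula for a single ideal cannot prove Theorem A. We use all boundaries at once. Let $S$ be a complete normal local domain of residue characteristic $p$, with absolute integral closure $S^+$. To a real valuation $w$ we attach a number $A^+(w)$, which measures the norms at $w$ of all $S$-linear maps $S^+\to\omega_S$ (Definition \ref{def.Aplus}). The adjunction theorem of \cite{MSTWW} then takes the following form.

\begin{theoremB}[Theorem \ref{thm.adjunction}]
Let $X=\Spec R$, where $R$ is a complete normal local domain of dimension at least two and residue characteristic $p>0$. Let $E$ be a divisor over $X$ whose center meets $D$ only at the closed point. Then there is a real valuation $w$ on $\DN$, centered at the closed point, such that $w(g|_D)\ge\ord_E(g)$ for all $g\in R$ and
\[
A^+_D(w)\le A_X(E)-\sigma(w).
\]
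Here $\sigma(w)\in[0,1]$ is the supremum of the fractional parts of the values of $w$.
\end{theoremB}

The term $\sigma(w)$ records that $\ord_E$ takes integer values. It is what allows us to reach the PLT case without resolution of singularities. To return from $w$ to a divisor, we prove a comparison theorem.

\begin{theoremC}[Theorem \ref{thm.comparison}]
Let $w$ be a real valuation centered at the maximal ideal of $S$. Then $A^+(w)$ is the lower limit of the log discrepancies of the divisorial valuations tending to $w$. If $w$ has cyclic value group and $A^+(w)<\infty$, then $w$ is divisorial and $A^+(w)$ is its log discrepancy.
\end{theoremC}

In \cite{MSTWW}, BCM-regularity also forces $D$ to be normal. This cannot hold in the generality of Theorem A, because there are non-normal PLT centers in positive characteristic \cite{CT19,Ber19}. We obtain the natural substitute.

\begin{corollaryD}[Corollary \ref{cor.homeo}]
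If $(\DN,\Theta)$ is KLT, then $\DN\to D$ is a universal homeomorphism.
\end{corollaryD}

We also deduce the total discrepancy formula conjectured in \cite[17.3]{K92} for schemes of finite type over $\bZ$ or over an excellent DVR of mixed characteristic (Corollary \ref{cor.total}). We do not decide whether $\mld_x(X,D+\Delta)=1$ forces $\mld_{x'}(\DN,\Theta)=1$. Some truncation in (b) should be expected, since the untruncated equality fails in characteristic zero \cite{NS24}.

Several of the ideas come from earlier work. Proposition \ref{prop.lift} is a dual form of the proof of \cite[Theorem A]{MSTWW}; compare the lifting theorem of \cite{BMP23}. The function $A^+$ is modeled on Canton's Frobenius log discrepancy \cite{Can}, and Theorem C should be compared with \cite{JM12} in characteristic zero. The passage from a filtration to a valuation in Section \ref{sec.adjunction} adapts an argument of Bergman \cite{Berg71}. Section \ref{sec.comparison} uses key polynomials and minimal pairs \cite{Mac36,APZ88}. For related uses of the different of a valued field extension, see \cite{Tem16,Maex}.

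\section{Definitions and basic properties}

All valuations are real valued, and sets of valuations carry the topology of pointwise convergence. Let $w$ be a valuation of a field $L$, and let $h\in\overline L$ have minimal polynomial $Y^m+c_1Y^{m-1}+\dots+c_m$ over $L$. We put
\[
w^\natural(h)=\min\{\overline w(h): \overline w \text{ extends } w \text{ to } \overline L\}=\min_i \frac{w(c_i)}{i}.
\]
This is continuous in $w$. We have $w^\natural(h^k)=kw^\natural(h)$ and $w^\natural(gh)\ge w^\natural(g)+w^\natural(h)$, with equality if a power of $g$ lies in $L$.

\subsection{Log discrepancies}

Let $T$ be an excellent normal domain with a dualizing complex, and let $L$ be a finitely generated extension of its fraction field. A \emph{divisor} $E$ of $L$ over $T$ is a DVR $\cO_E\supseteq T$ with fraction field $L$ that is essentially of finite type over $T$. The valuations $c\ord_E$ with $c\in\bR_{>0}$ are called \emph{divisorial}. The dualizing complex determines a one-dimensional $L$-vector space $\omega_L$ and a lattice $\omega_{\cO_E}\subseteq\omega_L$. For $0\ne\theta\in\omega_L$ we set
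\[
A(\theta,c\ord_E)=c\,(1+\ord_E\theta),\qquad A(\theta,E)=A(\theta,\ord_E).
\]
Suppose $K_T=\Div\theta$ and $n(K_T+\Gamma)=\Div f$. Then the log discrepancy of $(T,\Gamma)$ at $v$ is $A(\theta,v)-v(f)/n$. We use the following standard facts.

\begin{enumerate}
\item[(D1)] Let $\cO$ be a two-dimensional regular local ring essentially of finite type over $T$, with regular parameters $y,z$, and let $\theta$ generate $\omega_\cO$. A monomial valuation $v$ with commensurable positive weights is divisorial, and $A(\theta,v)=v(y)+v(z)$.
\item[(D2)] Let $T$ be local with fraction field $L$. Every divisor over $T$ extends to a divisor over $\widehat T$, with ramification index one and the same log discrepancies: pull back a proper model along the regular map $T\to\widehat T$. This gives a bijection between the divisors centered at the two maximal ideals.
\end{enumerate}

\begin{lemma}\label{lem.composite}
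Let $T$ be local with fraction field $L$, and let $E$ be a divisor of $L$ whose center $\frp$ is not the maximal ideal. Let $F$ be a divisor of the residue field of $E$ over $T/\frp$, centered at the maximal ideal. Then there are divisors $E_\ell$, for $\ell\ge1$, centered at the maximal ideal of $T$, with $\ord_{E_\ell}\ge\ord_E$ on $T$. For fixed $g\in L^\times$ and $0\neq\theta\in\omega_L$, and $\ell\gg0$, they satisfy
\[
\ord_{E_\ell}(g)=\ell\ord_E(g)+c(g),\qquad A(\theta,E_\ell)=\ell A(\theta,E)+c(\theta),
\]
where $c(g)$ and $c(\theta)$ do not depend on $\ell$. If $\ord_E(g)=0$, then $c(g)=\ord_F(g|_E)$. If $A(\theta,E)=0$, then $c(\theta)=A(\res_E\theta,F)$.
\end{lemma}

Such an $F$ always exists, because $T/\frp$ has positive dimension.

\begin{proof}
Let $W\subseteq\cO_E$ be the preimage of $\cO_F$, which is a valuation ring. Choose a finitely generated $T$-algebra $T_1\subseteq W$ such that $\cO_E$ is a localization of $T_1$ and $\cO_F$ is a localization of the image of $T_1$. This is possible because an element of $\cO_E\setminus W$ is a unit of $\cO_E$ whose inverse lies in $W$. The local ring of $T_1$ at the center of $W$ is catenary and has a height one prime with quotient $\cO_F$. So it has dimension two.

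Resolve this ring \cite{Lip78}, and let $\cO$ be the local ring of the resolution at the center of $W$. The image of $\cO$ in the residue field of $E$ is still $\cO_F$. Hence $\cO$ has regular parameters $y,z$ with $\cO_{(y)}=\cO_E$ and $\cO/(y)=\cO_F$. Let $\ord_{E_\ell}$ be the monomial valuation with weights $\ell,1$. If $g$ is a unit at $E$, then $\ord_{E_\ell}(g)=\ord_F(g|_E)$ for $\ell\gg0$. If moreover $\theta=gy^j\theta_0$, where $\theta_0$ generates $\omega_\cO$, then (D1) gives $A(\theta,E_\ell)=\ell(j+1)+1+\ord_F(g|_E)$. The assertions follow.
\end{proof}

\subsection{The $+$-log discrepancy}

From here to the end of Section \ref{sec.comparison}, $(S,\m)$ is a complete normal local domain of dimension $d\ge1$ and residue characteristic $p>0$. Unless we say otherwise, $L$ is its fraction field. Local duality gives $\Hom_S(M,\omega_S)=H^d_\m(M)^\vee$ for every $S$-module $M$. We need two results on the absolute integral closure $S^+\subseteq\overline L$.

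\begin{theorem}\label{thm.inputs}
\begin{enumerate}
\item[(a)] \textnormal{(\cite{HH92}, \cite{Bha20})} The $p$-adic completion of $S^+$ is a balanced big Cohen--Macaulay algebra. In particular, $H^i_\m(S^+)=0$ for $i<d$, and $S^+/(\underline x)S^+\to H^d_\m(S^+)$ is injective for every system of parameters $\underline x$.
\item[(b)] \textnormal{(\cite[Corollary 4.13]{BMP23}, applied to the canonical sheaf)} Suppose that $\theta\in\omega_S$ lies in the image of the trace $\omega_{S'}\to\omega_S$ for every finite normal domain extension $S'$ of $S$. Then $\theta\in H^0(Y,\omega_Y)$ for every normal $Y$ that is proper and birational over $\Spec S$.
\end{enumerate}
\end{theorem}

Put $\cH_S=\Hom_S(S^+,\omega_S)$. It is nonzero by (a), and each $\psi\in\cH_S$ extends to an $L$-linear map $\overline L\to\omega_L$. A valuation is \emph{centered over $\m$} if it is nonnegative on $S$ and positive on $\m$.

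\begin{definition}\label{def.Aplus}
Let $w$ be a valuation of $L$ that is nonnegative on $S$, and let $0\ne\theta\in\omega_L$. The \emph{$+$-log discrepancy} is
\[
A^+(\theta,w)=\sup\{w^\natural(h): h\in\overline L,\ \psi\in\cH_S,\ \psi(h)=\theta\}\in\bR\cup\{\infty\}.
\]
If $w$ is centered over $\m$, we also put
\[
\Adiv(\theta,w)=\sup_{U\ni w}\ \inf_{v\in U}A(\theta,v).
\]
Here $U$ runs over the neighborhoods of $w$, $v$ runs over the divisorial valuations centered over $\m$, and $\inf\emptyset=\infty$. We define $\Adiv$ in the same way on any finitely generated extension of $L$.
\end{definition}

The function $\Adiv(\theta,-)$ is lower semicontinuous. Multiplying $\theta$ by $g$ adds $w(g)$ to each of $A$, $A^+$ and $\Adiv$. So it suffices to compare them on one $\theta$.

\begin{lemma}\label{lem.easy}
We have $A^+(\theta,v)\le A(\theta,v)$ for every divisorial valuation $v$ of $L$ over $S$. We have $A^+(\theta,w)\le\Adiv(\theta,w)$ for every $w$ centered over $\m$.
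\end{lemma}

\begin{proof}
Suppose $\psi(h)=\theta$. We may take $v=\ord_E$, where $E$ lies on a normal proper birational model $Y$. Let $S'$ and $Y'$ be the normalizations of $S$ and $Y$ in $L(h)$. The element $\psi|_{S'}$ of $\Hom_S(S',\omega_S)=\omega_{S'}$ extends to $S^+$. By Theorem \ref{thm.inputs}(b), it lies in $H^0(Y',\omega_{Y'})$. Thus $\psi$ maps the integral closure of $\cO_E$ in $L(h)$ into $\omega_{\cO_E}$. This gives $\ord_E\theta\ge\lfloor v^\natural(h)\rfloor$, so $A(\theta,v)\ge v^\natural(h)$. The second assertion follows because $v^\natural(h)$ is continuous in $v$.
\end{proof}

\subsection{Finite extensions}

Let $L'/L$ be a finite separable extension of fields, and let $w'$ extend a nontrivial valuation $w$ of $L$. Using the completions at $w'$ and $w$, define the \emph{log different}
\[
\delta(w'/w)=\inf_{0\ne g\in\widehat{L'}}\big(w(\Tr_{\widehat{L'}/\widehat L}\,g)-w'(g)\big)\in[0,\infty).
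\]
It is additive in towers, as one sees by multiplying $g$ by elements of the intermediate field. The trace $\Tr_{L'/L}$ is the sum of the local traces, and $L'$ is dense in the product of its completions above $w$. This gives two facts.

\begin{enumerate}
\item[(T1)] For each $0\neq g\in L'$, some extension $w'$ of $w$ satisfies $\delta(w'/w)+w'(g)\le w(\Tr g)$.
\item[(T2)] Given $w'$, $\epsilon>0$ and $C\in\bR$, there is $0\neq g\in L'$ such that $w(\Tr g)\le w'(g)+\delta(w'/w)+\epsilon$, and $w''(g)\ge w'(g)+C$ for all the other extensions $w''$ of $w$.
\end{enumerate}

We identify $\omega_{L'}$ with $L'\otimes_L\omega_L$ by means of the field trace.

\begin{lemma}\label{lem.finite}
Let $L$ be finitely generated over the fraction field of $S$. Let $L'/L$ be finite and separable, let $w'$ extend a valuation $w$ centered over $\m$, and let $0\neq\theta\in\omega_L$. Put $\delta=\delta(w'/w)$.
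\begin{enumerate}
\item[(a)] If $w$ is divisorial, then so is $w'$, and $A(\theta,w')=A(\theta,w)+\delta$.
\item[(b)] $\Adiv(\theta,w')\le\Adiv(\theta,w)+\delta$.
\item[(c)] If $L$ is the fraction field of $S$, then $A^+(\theta,w')=A^+(\theta,w)+\delta$. The left side is computed on the normalization $S'$ of $S$ in $L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Excellence shows that $w'$ is divisorial. Scale so that $w$ has value group $\bZ$. Let $e$ be the ramification index and $\mathfrak d$ the exponent of the different. Then $A(\theta,w')=A(\theta,w)+(\mathfrak d-e+1)/e$. The local trace maps the $j$-th power of the maximal ideal onto the $\lfloor(j+\mathfrak d)/e\rfloor$-th power. Hence $\delta=(\mathfrak d-e+1)/e$.

(b) Let $v_i\to w$ be a net of divisorial valuations with $A(\theta,v_i)\le b$. Fix $\epsilon>0$ and take $g$ from (T2) with $C=\delta+\epsilon+1$. By (T1) there are extensions $v_i'$ of $v_i$ with
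\[
\delta(v_i'/v_i)+v_i'(g)\le v_i(\Tr g).
\]
For $h\in L'^\times$, the number $v'_i(h)$ lies between $v_i^\natural(h)$ and $-v_i^\natural(1/h)$, and both bounds converge. So a subnet of the $v_i'$ converges to an extension $w''$ of $w$. The displayed inequality gives $w''(g)\le w(\Tr g)$, which forces $w''=w'$. It also gives $\limsup\delta(v_i'/v_i)\le\delta+\epsilon$. Now apply (a).

(c) By additivity of the log different, we may pass to a Galois closure and assume that $L'/L$ is Galois. By symmetry, $\delta$ and $A^+(\theta,w')$ are then the same for all extensions $w'$. Duality gives a bijection $\cH_{S'}\to\cH_S$, $\psi'\mapsto\psi=\Tr\circ\,\psi'$.

Suppose $\psi(h)=\theta$. Then $\psi'(h)=g\theta$ with $\Tr g=1$, and (T1) gives an extension $w''$ with $w''(g)\le-\delta$. Since $\psi'(h/g)=\theta$, we get $A^+(\theta,w'')\ge w^\natural(h)+\delta$.

Conversely, suppose $\psi'(h)=\theta$. Take $g$ from (T2), with $C$ so large that $w^\natural(gh)=w'(g)+w'^\natural(h)$. Then $\psi(gh/\Tr g)=\theta$, so $A^+(\theta,w)\ge w'^\natural(h)-\delta-\epsilon$.
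\end{proof}

Finally, we need a substitute for a test element.

\begin{lemma}\label{lem.test}
There is $0\ne\theta_0\in\omega_S$ with the following property. For every $0\ne b\in S$, there are $\ell\ge1$ and $\psi\in\cH_S$ with $\psi(b^{1/\ell})=\theta_0$.
\end{lemma}

\begin{proof}
Let $J_b=\{\psi(b^{1/\ell}):\psi\in\cH_S,\ \ell\ge1\}$. This is an increasing union of submodules of $\omega_S$, and $J_{bb'}\subseteq J_b\cap J_{b'}$. We must show that $\bigcap_bJ_b\neq0$.

Let $T\subseteq S$ be a finite extension with $T$ complete regular local, and choose $0\ne b'\in T\cap bS$. Comparing values under a valuation of $\overline L$ centered over $\m$ shows that $b'^{1/\ell}\notin\m_TS^+$ for $\ell\gg0$. By Theorem \ref{thm.inputs}(a), the map $H^d_{\m_T}(T)\to H^d_{\m_T}(S^+)$ given by multiplication by $b'^{1/\ell}$ is nonzero on the socle. So it is injective. Dually, some element of $\Hom_T(S^+,T)=\cH_S$ sends $b'^{1/\ell}$ to $1$. Thus the trace $\omega_S\to T$ maps $J_b$ onto $T$, and $J_b\not\subseteq\m_T\omega_S$ for every $b$.

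If the intersection were zero, then $\omega_S^\vee$ would be the directed union of the submodules $(\omega_S/J_b)^\vee$. One of them would contain the finite length module $(\omega_S/\m_T\omega_S)^\vee$. This means that $J_b\subseteq\m_T\omega_S$, a contradiction.
\end{proof}

\section{Adjunction for valuations}\label{sec.adjunction}

In this section $X=\Spec R$, where $(R,\m_R)$ is a complete normal local domain of dimension $r\geq 2$ and residue characteristic $p>0$. Let $I$ be the ideal of $D$, and let $S$ be the normalization of $R/I$. Fix a prime $I^+$ of $R^+$ lying over $I$, so that $R^+/I^+=S^+$. A bar over an element of $R^+$ denotes its image in $S^+$.

Choose $\theta\in\omega_R(D)$ that generates this module at the generic point of $D$. Then $\Div\theta=-D+G$, where $G\ge0$ does not contain $D$. Choose $f\in R$ with $\Div f=n(G+\Delta)$, fix a root $\phi=f^{1/n}\in R^+$, and put $\bar\theta=\res_D\theta$. The different is $\Theta=\frac1n\Div\bar f-\Div\bar\theta$; see \cite[Section 2.1]{MSTWW}. Hence
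\[
A_X(E)=A(\theta,E)-\tfrac1n\ord_E(f),\qquad A_D(F)=A(\bar\theta,F)-\tfrac1n\ord_F(\bar f).
\]
Accordingly, we put $A_D^+(w)=A^+(\bar\theta,w)-w(\bar f)/n$.

Let $\mathcal P$ be the set of $S$-linear maps $\Psi\colon S^+\to L$ of the form $\Psi(h)=\psi(\bar\phi h)/\bar\theta$, with $\psi\in\cH_S$. By clearing denominators, we have
\begin{equation}\label{eq.Aplus}
A^+_D(w)=\sup\{w^\natural(h)-w(\Psi(h)) : \Psi\in\mathcal P,\ h\in S^+,\ \Psi(h)\ne0\}.
\end{equation}

\begin{proposition}\label{prop.lift}
Every $\Psi\in\mathcal P$ lifts to an $R$-linear map $\widetilde\Psi\colon R^+\to R$. In particular, $\Psi$ takes values in $S$. The lift can be chosen so that for every divisor $E$ over $X$, with $v=\ord_E$,
\[
v(\widetilde\Psi(h))\ge\lceil v^\natural(h)-A_X(E)\rceil\qquad\text{for all }h\in R^+.
\]
\end{proposition}

\begin{proof}
Let $\Psi$ come from $\psi\in\cH_S$. Since $H^{r-1}_{\m_R}(R^+)=0$, the connecting map $H^{r-1}_{\m_R}(S^+)\to H^r_{\m_R}(I^+)$ is injective. Its Matlis dual is a surjection $\Hom_R(I^+,\omega_R)\to\cH_S$. Let $\widetilde\psi$ be a preimage of $\psi$, and extend it linearly to the fraction field of $R^+$.

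For $h\in R^+$, multiplication by $h$ maps the sequence $0\to I\to R\to R/I\to0$ to the sequence $0\to I^+\to R^+\to S^+\to0$. The dual of the connecting map of the first sequence is the residue map $\Hom_R(I,\omega_R)=\omega_R(D)\to\omega_{R/I}$. By naturality,
\[
\widetilde\psi(h)\in\omega_R(D)=R(G)\,\theta\qquad\text{and}\qquad\res_D\widetilde\psi(h)=\psi(\bar h).
\]
Put $\widetilde\Psi(h)=\widetilde\psi(\phi h)/\theta$. Since $\frac1n\Div f\ge G$, this element has nonnegative order at every height one prime of $R$. So it lies in $R$, and it reduces to $\Psi(\bar h)$.

Fix $0\ne y\in I$. For each $\ell$ we have $y^{1/\ell}\in I^+$, so $\widetilde\psi(y^{1/\ell}\cdot-)$ belongs to $\cH_R$. This map sends $\phi h/y^{1/\ell}$ to $\widetilde\Psi(h)\theta$. Lemma \ref{lem.easy} therefore gives
\[
v(\widetilde\Psi(h))+A(\theta,v)\ge v^\natural(h)+v(f)/n-v(y)/\ell .
\]
Let $\ell\to\infty$, and use that $v(\widetilde\Psi(h))$ is an integer or $\infty$.
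\end{proof}

For a valuation $w$ of $L$, put $\sigma(w)=\sup\{\gamma-\lfloor\gamma\rfloor:\gamma\in w(L^\times)\}$.

\begin{theorem}\label{thm.adjunction}
Let $E$ be a divisor over $X$ with center $\frp$, and suppose that $\frp+I$ is $\m_R$-primary. Then there is a valuation $w$ of $L$, centered over the maximal ideal of $S$, such that
\[
w(\bar g)\ge\ord_E(g)\ \text{ for all }g\in R,\qquad A_D^+(w)\le A_X(E)-\sigma(w).
\]
\end{theorem}

\begin{proof}
Write $v=\ord_E$ and $a=A_X(E)$. By a \emph{gauge} we mean a function $\mu\colon S^+\to[0,\infty]$ with $\mu(0)=\infty$ and $\mu(1)=0$, such that
\[
\mu(g+h)\ge\min\{\mu(g),\mu(h)\},\qquad\mu(gh)\ge\mu(g)+\mu(h),\qquad\mu(h^k)=k\mu(h).
\]
We call a gauge \emph{admissible} if
\begin{equation}\label{eq.admissible}
\mu(\Psi(h))\ge\lceil\mu(h)-a\rceil\qquad\text{for all }\Psi\in\mathcal P,\ h\in S^+.
\end{equation}
We will use repeatedly that the ceiling function is lower semicontinuous.

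\emph{Step 1: restricting $v$ to $D$.} For $h\in S^+$, put
\[
\nu(h)=\sup\{v^\natural(\tilde h):\tilde h\in R^+\text{ lifts }h\}.
\]
We claim that $\nu$ is an admissible gauge, and that it is finite on nonzero elements.

The first two inequalities are clear. To see that $\nu(h^k)\le k\nu(h)$, let $g\in R^+$ lift $h^k$. The polynomial $Y^k-g$ splits over $R^+$. Since $S^+$ is a domain, one of its roots lifts $h$, and $v^\natural$ takes the value $v^\natural(g)/k$ on that root. Condition \eqref{eq.admissible} follows from Proposition \ref{prop.lift} by taking the supremum over lifts.

For finiteness, Izumi's theorem \cite{Ree89} gives a constant $C$ such that $v(g)\le C\ord_{\m_R}(g)$ for all $g\in R$. (If $\frp\ne\m_R$, apply it to the divisor $E_1$ of Lemma \ref{lem.composite}.) Choose a valuation $u$ of $\overline L$, nonnegative on $S^+$, whose values on the image of $\m_R$ are at least $C$. Then $u(\bar g)\ge v(g)$ for $g\in R$. Reducing the minimal polynomial of $\tilde h$ modulo $I$ shows that $u(h)\ge v^\natural(\tilde h)$. So $\nu\le u$, which proves the claim.

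\emph{Step 2: making an element multiplicative.} Let $\mu$ be an admissible gauge, and let $b\in S$ satisfy $\mu(b)<\infty$. The sequence $\mu(b^kh)-k\mu(b)$ is nondecreasing in $k$. Call its limit $\mu_b(h)$. It is immediate that $\mu_b$ is a gauge, that $\mu_b\geq\mu$, and that
\[
\mu_b(bh)=\mu(b)+\mu_b(h).
\]
We check that $\mu_b$ is admissible. Choose $k\to\infty$ along a sequence for which $k\mu(b)$ differs from an integer by $\epsilon_k\to0$. Write $\mu(b^kh)=k\mu(b)+\gamma_k$, so that $\gamma_k\to\mu_b(h)$. Since $\Psi$ is $S$-linear,
\[
\mu_b(\Psi(h))\ge\mu(\Psi(b^kh))-k\mu(b)\ge\lceil\gamma_k+\epsilon_k-a\rceil-\epsilon_k .
\]
The lower limit of the right side is at least $\lceil\mu_b(h)-a\rceil$, as required.

\emph{Step 3: a maximal gauge is a valuation on $S$.} Take $\theta_0$ from Lemma \ref{lem.test}, and put $c=\bar f\theta_0/\bar\theta$. For every $0\neq b\in S$, there are $\Psi\in\mathcal P$ and $\ell\geq1$ with
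\begin{equation}\label{eq.test}
c=\Psi(\bar\phi^{\,n-1}b^{1/\ell}).
\end{equation}
In particular $c$ is a nonzero element of $S$, so $\nu(c)<\infty$.

Consider the set of admissible gauges $\mu\ge\nu$ such that $\mu(ch)=\nu(c)+\mu(h)$ for all $h$. It contains $\nu_c$. It is closed under pointwise suprema of chains, and under the operations $\mu\mapsto\mu_b$. By Zorn's lemma it has a maximal element $\mu$.

If $\mu(b)=\infty$ for some $0\neq b\in S$, then \eqref{eq.admissible} and \eqref{eq.test} give $\mu(c)=\infty$. This is impossible, since $\mu(c)=\nu(c)$. So $\mu_b$ is defined for all $0\ne b\in S$, and $\mu_b=\mu$ by maximality. Thus $\mu(bh)=\mu(b)+\mu(h)$ for $b\in S$ and $h\in S^+$. In particular, $\mu|_S$ extends to a valuation $w$ of $L$.

For $g\in R$ we have $w(\bar g)\ge\nu(\bar g)\ge v(g)$. Since $\frp S$ is primary to the maximal ideal of $S$, the valuation $w$ is centered there.

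\emph{Step 4: the bound on $A_D^+(w)$.} Let $h\in S^+$ have minimal polynomial $Y^m+c_1Y^{m-1}+\dots+c_m$, so $c_i\in S$. Then $m\mu(h)\ge\min_i\big(w(c_i)+(m-i)\mu(h)\big)$, and therefore $\mu(h)\ge w^\natural(h)$.

Suppose $\Psi(h)\ne0$. Let $0\ne b\in S$, and put $\gamma=w(b)+w(\Psi(h))$. Applying \eqref{eq.admissible} to $bh$ gives $\lfloor\gamma\rfloor\ge w(b)+w^\natural(h)-a$. Equivalently,
\[
w^\natural(h)-w(\Psi(h))\le a-(\gamma-\lfloor\gamma\rfloor).
\]
A closed subsemigroup of $\bR/\bZ$ is a subgroup. So, as $b$ varies, the classes of $\gamma$ are dense in the closure of the image of $w(L^\times)$ in $\bR/\bZ$. The supremum of their fractional parts is therefore $\sigma(w)$. We conclude by \eqref{eq.Aplus}.
\end{proof}

\section{Comparison with the log discrepancy from birational geometry}\label{sec.comparison}

The goal of this section is the following result.

\begin{theorem}\label{thm.comparison}
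Let $w$ be a valuation of $L$ centered over $\m$, and let $0\ne\theta\in\omega_L$.
\begin{enumerate}
\item[(a)] $A^+(\theta,w)=\Adiv(\theta,w)$.
\item[(b)] If $w(L^\times)$ is cyclic and $A^+(\theta,w)<\infty$, then $w$ is divisorial and $A^+(\theta,w)=A(\theta,w)$.
\end{enumerate}
\end{theorem}

We will add one variable at a time. Until the proof of the theorem, let $S=\Tt$, where $T$ is a complete normal local domain of positive dimension with fraction field $L_0$. Let $w$ be centered over $\m$, and put $w_0=w|_{L_0}$. We have $\omega_S=\omega_T\otimes_TS\,dt$. Fix $0\neq\theta\in\omega_{L_0}$, and write $\eta=\theta\wedge dt$.

\begin{lemma}\label{lem.linear}
For every $\alpha\in L_0$, we have $A^+(\eta,w)\ge A^+(\theta,w_0)+w(t-\alpha)$.
\end{lemma}

\begin{proof}
Suppose first that $\alpha\in\m_T$. Let $s=(t-\alpha)^{1/\ell}\in S^+$, and let $M=T^+\otimes_TT\llbracket s\rrbracket$. We claim that $H^d_\m(M)\to H^d_\m(S^+)$ is injective.

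Every element of the kernel is killed by a power of $s$, so it suffices to consider elements killed by $s$. These come from $H^{d-1}_\m(M/sM)=H^{d-1}_{\m_T}(T^+)$. The map $T^+\to S^+/sS^+$ has a retraction, given by the quotient by a prime of $S^+$ lying over $sT\llbracket s\rrbracket$. Moreover, $H^{d-1}_\m(S^+/sS^+)\to H^d_\m(S^+)$ is injective by Theorem \ref{thm.inputs}(a). This proves the claim. By duality, every $S$-linear map $M\to\omega_S$ extends to $S^+$.

The ring $T\llbracket s\rrbracket$ is free over $S$ with basis $1,s,\dots,s^{\ell-1}$. So for each $\psi_0\in\cH_T$ there is $\psi\in\cH_S$ with $\psi(hs^{\ell-1})=\psi_0(h)\wedge dt$ for all $h\in T^+$. This gives
\[
A^+(\eta,w)\ge A^+(\theta,w_0)+(1-1/\ell)\,w(t-\alpha),
\]
and we let $\ell\to\infty$.

Now let $\alpha$ be arbitrary. If $w(t-\alpha)\le w(t)$, use the case $\alpha=0$. Otherwise $w(\alpha)=w(t)>0$. Write $\alpha=a/b$ with $a,b\in\m_T$, and consider $Q(Y)=Y^\ell+bY-a$, where $\ell$ is a large multiple of $p$. Its splitting field $L_0'$ is Galois over $L_0$. Its roots $\beta_i$ lie in the maximal ideal of the normalization $T'$ of $T$ in $L_0'$.

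The ring $T'\llbracket t\rrbracket$ is the normalization of $S$ in the field $L'=L'_0\otimes_{L_0}L$. Let $w'$ extend $w$ to $L'$, and put $w'_0=w'|_{L_0'}$. We have
\[
\sum_i\frac1{\alpha-\beta_i}=\frac{Q'(\alpha)}{Q(\alpha)}=\frac{\ell\alpha^{\ell-1}+b}{\alpha^\ell}.
\]
So for $\ell\gg0$, some root $\beta$ satisfies $w'(\alpha-\beta)\ge\ell w(\alpha)-w(b)>w(t-\alpha)$. Hence $w'(t-\beta)=w(t-\alpha)$. The first case, applied to $T'$ and $\beta$, and Lemma \ref{lem.finite}(c) give
\[
A^+(\eta,w)+\delta(w'/w)\ge A^+(\theta,w_0)+\delta(w'_0/w_0)+w(t-\alpha).
\]
It remains to see that $\delta(w'/w)\le\delta(w_0'/w_0)$. Choose $g\in L_0'$ by (T2) with $C=0$, and apply (T1) to $g$ in $L'/L$. Some extension $w''$ of $w$ then has $\delta(w''/w)\le\delta(w_0'/w_0)+\epsilon$. Since $L'/L$ is Galois, all extensions of $w$ have the same log different.
\end{proof}

We next approximate $w$ on $L_0(t)$ by the valuations attached to discs. Fix an extension $\overline w$ of $w$ to $\overline L$, and put
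\[
B_r=\{\alpha\in\overline{L_0}:\overline w(t-\alpha)\ge r\},\qquad r^*=\sup_{\alpha\in\overline{L_0}}\overline w(t-\alpha)\in(0,\infty].
\]
Let $r>0$ be a real number with $B_r\neq\emptyset$, and let $\alpha\in B_r$. The formula
\[
w_r\Big(\sum c_i(t-\alpha)^i\Big)=\min_i\big(\overline w(c_i)+ir\big)
\]
defines a valuation of $\overline{L_0}(t)$ with $w_r(t-\beta)=\min\{r,\overline w(t-\beta)\}$ for all $\beta\in\overline{L_0}$. So $w_r$ does not depend on $\alpha$. We regard it as a valuation of $L_0(t)$. Then $w_r\le w$ on $L_0[t]$, and $w_r\to w$ on $L_0(t)$ as $r\to r^*$.

Let $m=m(r)$ be the least degree over $L_0$ of an element of $B_r$. Choose $\alpha\in B_r$ of degree $m$, and let $P\in L_0[t]$ be its minimal polynomial. A monic $Q\in L_0[t]$ has a root in $B_r$ as soon as $\overline w(Q(\alpha))\ge r\deg Q$. This has two consequences.

First, if $P$ is inseparable, we may replace it by $P+ct$ with $0\ne c\in L_0$ of large value. So we may assume that $\alpha$ is separable, and we then call $P$ a \emph{key polynomial for $r$}. Second, $P$ is irreducible over the completion $\widehat{L_0}$. Otherwise, approximating a factor would produce an element of $B_r$ of smaller degree. Thus $w_0$ has a unique extension $w_0'$ to $L_0'=L_0(\alpha)$.

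A nonzero $g\in L_0[t]$ of degree less than $m$ has no root in $B_r$, so
\begin{equation}\label{eq.small}
w(g)=w_r(g)=w_0'(g(\alpha)).
\end{equation}
For polynomials $g_i\in L_0[t]$ of degree less than $m$, we also have
\begin{equation}\label{eq.expansion}
w_r\Big(\sum_ig_iP^i\Big)=\min_i\big(w_r(g_i)+i\,w_r(P)\big).
\end{equation}
Indeed, if $g=g_0+Pq$, then $w_r(g)\le w_0'(g(\alpha))=w_r(g_0)$. Hence $w_r(g)=\min\{w_r(g_0),w_r(Pq)\}$, and we conclude by induction. Finally, put
\[
\chi_j=\sup\{w(g):g\in L_0[t]\text{ is monic of degree }j\}.
\]

\begin{proposition}\label{prop.key}
Let $P$ be a key polynomial for $r$, of degree $m$. Then $\chi_{m-1}<\infty$, and
\begin{align}
A^+(\eta,w)&\ge A^+(\theta,w_0)+w(P)-\chi_{m-1},\label{eq.lower}\\
\Adiv(\eta,w_r)&\le\Adiv(\theta,w_0)+w_r(P)-\chi_{m-1}.\label{eq.upper}
\end{align}
If $w_0$ is divisorial and $r\in\bQ\cdot w_0(L_0^\times)$, then $w_r$ is divisorial, and \eqref{eq.upper} holds with $A$ in place of $\Adiv$ on both sides.
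\end{proposition}

\begin{proof}
By Euler's formula, if $\deg g<m$, then the trace of $g(\alpha)/P'(\alpha)$ is the coefficient of $t^{m-1}$ in $g$. Since $w_0'$ is the only extension of $w_0$, equation \eqref{eq.small} gives
\begin{equation}\label{eq.different}
\delta(w_0'/w_0)=w(P')-\chi_{m-1}.
\end{equation}
In particular $\chi_{m-1}$ is finite.

We prove \eqref{eq.lower}. Let $L'=L_0'\otimes_{L_0}L$. By Lagrange interpolation, the element $P(t)/\big((t-\alpha)P'(\alpha)\big)$ of $L'$ has trace $1$. By (T1) and \eqref{eq.small}, some extension $w'$ of $w$ to $L'$ satisfies
\[
\delta(w'/w)\le w'(t-\alpha)+w(P')-w(P).
\]
The restriction of $w'$ to $L_0'$ is $w_0'$. Apply Lemma \ref{lem.linear} over the normalization of $T$ in $L_0'$, and use Lemma \ref{lem.finite}(c) twice. We obtain
\[
A^+(\eta,w)\ge A^+(\theta,w_0)+\delta(w_0'/w_0)+w'(t-\alpha)-\delta(w'/w).
\]
Together with \eqref{eq.different}, these two inequalities give \eqref{eq.lower}.

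We prove \eqref{eq.upper} using the separable extension $L_0(P)\subseteq L_0(t)$ of degree $m$. Put $\rho=w_r(P)>0$. By \eqref{eq.expansion}, the restriction $u$ of $w_r$ to $L_0(P)$ is the Gauss extension of $w_0$ with $u(P)=\rho$.

We claim that $w_r$ is the only extension of $u$. The elements $1,\alpha,\dots,\alpha^{m-1}$ are linearly independent over $\widehat{L_0}$. So by \eqref{eq.small} there is a constant $C$ such that
\[
w_r\Big(\sum_{j<m}c_jt^j\Big)\le\min_ju(c_j)+C
\]
for all $c_j\in L_0$. By \eqref{eq.expansion} the same inequality holds for all $c_j\in L_0[P]$. Hence $1,t,\dots,t^{m-1}$ remain linearly independent over the completion of $L_0(P)$. The local degree at $w_r$ is therefore $m$, which proves the claim.

If $g\in L_0[t]$ is monic of degree $m-1$, Euler's formula shows that $g(t)/P'(t)$ has trace $1$ in $L_0(P)$. By (T1), the claim and \eqref{eq.small},
\begin{equation}\label{eq.different2}
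\delta(w_r/u)\le w(P')-\chi_{m-1}.
\end{equation}

Let $v$ be a divisorial valuation of $L_0$, and let $v'$ be its Gauss extension to $L_0(P)$ with $v'(P)=\rho'$, where $0<\rho'\in\bQ\cdot v(L_0^\times)$. By (D1), $v'$ is divisorial and $A(\theta\wedge dP,v')=A(\theta,v)+\rho'$. Letting $v\to w_0$ and $\rho'\to\rho$, we get
\[
\Adiv(\theta\wedge dP,u)\le\Adiv(\theta,w_0)+\rho .
\]
Since $\theta\wedge dP=P'\eta$, inequality \eqref{eq.upper} follows from Lemma \ref{lem.finite}(b) and \eqref{eq.different2}. For the last assertion, take $v=w_0$ and $\rho'=\rho$, and use Lemma \ref{lem.finite}(a) instead.
\end{proof}

\begin{lemma}\label{lem.increase}
Suppose that the supremum $r^*$ is not attained. For a key polynomial $P$ of degree $m$, put $\kappa(P)=w(P)-\chi_{m-1}$. Then there is a key polynomial $P_1$, for some larger $r$, with $\kappa(P_1)>\kappa(P)$.
\end{lemma}

\begin{proof}
For $r$ close to $r^*$, the disc $B_r$ contains no root of $P$. The function $m(r)$ is nondecreasing and integer valued. So there are $r_1<r_2<r^*$ in this range with $m(r_1)=m(r_2)$. Call this number $m_1$, and let $P_1$ be a key polynomial for $r_2$. It is also a key polynomial for $r_1$, and $w_{r_1}(P_1)<w_{r_2}(P_1)\le w(P_1)$.

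Let $g$ be monic of degree $m_1-1$. Write $Pg=qP_1+g_0$ with $\deg g_0<m_1$. Then $q$ is monic of degree $m-1$. Neither $P$ nor $g$ has a root in $B_{r_1}$. So \eqref{eq.expansion}, applied to $P_1$, gives
\[
w(P)+w(g)=w_{r_1}(Pg)\le w_{r_1}(qP_1)\le\chi_{m-1}+w_{r_1}(P_1).
\]
Taking the supremum over $g$, we find $\kappa(P)\le w_{r_1}(P_1)-\chi_{m_1-1}<\kappa(P_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.comparison}]
By Lemma \ref{lem.easy}, we only need the lower bounds on $A^+$ and the divisoriality in (b). We argue by induction on $d$.

If $d=1$, then $S$ is a DVR and $w$ is divisorial. Let $\pi$ be a uniformizer and $\theta$ a generator of $\omega_S$, so that $A(\theta,w)=w(\pi)$. There is an $S$-linear map $S[\pi^{1/\ell}]\to\omega_S$ sending $\pi^{1-1/\ell}$ to $\theta$. Since $S[\pi^{1/\ell}]$ is normal, $H^1_\m(S[\pi^{1/\ell}])\to H^1_\m(S^+)$ is injective. So this map extends to $S^+$. Letting $\ell\to\infty$ gives $A^+(\theta,w)\ge w(\pi)$.

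Let $d\ge2$. The ring $S$ is a finite, generically separable extension of $\Tt$ for some complete regular local ring $T$. This is Cohen's structure theorem in mixed characteristic, and the Cohen--Gabber theorem \cite[Expos\'e VI]{ILO14} in characteristic $p$. By Lemma \ref{lem.finite}, both statements pass from $\Tt$ to $S$. So we may assume that $S=\Tt$, and we use the notation above.

(a) By Proposition \ref{prop.key} and induction, $\Adiv(\eta,w_r)\le A^+(\eta,w)$ for all $0<r<r^*$. Lower semicontinuity gives $\Adiv(\eta,w|_{L_0(t)})\le A^+(\eta,w)$.

Let $v_i\to w|_{L_0(t)}$ be a net of divisorial valuations centered over $\m_T$. Eventually $v_i(t)>0$, so $v_i$ is centered at the ideal $(\m_T,t)$ of $T[t]$. By (D2), $v_i$ extends to a divisorial valuation of $L$ with the same log discrepancy. These extensions converge to $w$. Indeed, given $0\ne g\in S$, write $g=g_0+t^\ell g_1$ with $g_0\in T[t]$, $g_1\in S$ and $\ell w(t)>w(g)$. Then $w(g)=w(g_0)$, and eventually $v_i(g)=v_i(g_0)$. Hence $\Adiv(\eta,w)\le A^+(\eta,w)$.

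(b) Lemma \ref{lem.linear} shows that $A^+(\theta,w_0)<\infty$. By induction, $w_0$ is divisorial and $A^+(\theta,w_0)=A(\theta,w_0)$. The numbers $\kappa(P)$ lie in the cyclic group $w(L^\times)$, and they are bounded above by \eqref{eq.lower}. So Lemma \ref{lem.increase} shows that $r^*$ is attained.

It follows that $w=w_{r^*}$ on $L_0(t)$, and that $r^*\in\bQ\cdot w(L^\times)=\bQ\cdot w_0(L_0^\times)$. By Proposition \ref{prop.key}, $w|_{L_0(t)}$ is divisorial and
\[
A(\eta,w|_{L_0(t)})\le A^+(\eta,w).
\]
As we saw in (a), a valuation centered over $\m$ is determined by its restriction to $T[t]$. Thus $w$ is the divisorial valuation given by (D2), and $A(\eta,w)\le A^+(\eta,w)$.
\end{proof}

\section{Application to log terminal and log canonical singularities}

We return to the setting of the introduction. Fix an ideal sheaf $\fra$ on $X$ that does not vanish along $D$, and a real number $\lambda\ge0$. Put
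\[
A_X(E;\fra^\lambda)=A_X(E)-\lambda\ord_E(\fra),\qquad A_D(F;\fra^\lambda)=A_D(F)-\lambda\ord_F(\fra\cO_{\DN}).
\]
We first recall the easy direction of adjunction; compare \cite[Lemma 4.8]{Kol13}.

\begin{lemma}\label{lem.adjunction}
Let $F$ be a divisor over $\DN$ centered at $x'$, and let $x\in X$ be the image of $x'$. Then there is an exceptional divisor $E$ over $X$, centered at $x$, with $A_X(E;\fra^\lambda)=A_D(F;\fra^\lambda)$.
\end{lemma}

\begin{proof}
Choose $\theta$ and $f$ on $\cO_{X,x}$ as in Section \ref{sec.adjunction}. Apply Lemma \ref{lem.composite} to the divisors $D$ and $F$, and take $E=E_\ell$ for $\ell\gg0$.
\end{proof}

\begin{theorem}\label{thm.main}
Let $E\ne D$ be a divisor over $X$ with $a=A_X(E;\fra^\lambda)<1$. Let $x$ be a generic point of the intersection of $D$ with the center of $E$, and suppose that $x$ has positive residue characteristic. Then for every $x'\in\DN$ over $x$, there is a divisor $F$ centered at $x'$ such that
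\[
A_D(F;\fra^\lambda)\le a\ \text{ if }a\ge0,\qquad A_D(F;\fra^\lambda)<0\ \text{ if }a<0 .
\]
\end{theorem}

\begin{proof}
Since $E\ne D$, the point $x$ has codimension at least two in $X$. Let $R=\widehat\cO_{X,x}$. The pullback of $D$ to $\Spec R$ is reduced, and the normalization of one of its components is $S=\widehat\cO_{\DN,x'}$. Replace $D$ by this component, and add the other components to $\Delta$. The resulting different is the pullback of $\Theta$, because both are computed from the same $\theta$ and $f$. By (D2), $E$ extends to a divisor over $R$ with the same log discrepancy, whose center meets $D$ only at the closed point. Again by (D2), it suffices to find $F$ over $S$.

Let $w$ be the valuation given by Theorem \ref{thm.adjunction}, and let $\Gamma=w(L^\times)$. Since $w(\fra S)\ge\ord_E(\fra)$, we have
\begin{equation}\label{eq.final}
A_D^+(w)-\lambda\,w(\fra S)\le a-\sigma(w).
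\end{equation}

Suppose that $\Gamma$ has infinite image in $\bR/\bZ$. Then $\sigma(w)=1$, so the right side of \eqref{eq.final} is negative. The function $v\mapsto v(\bar f)/n+\lambda v(\fra S)$ is continuous. By Theorem \ref{thm.comparison}(a), some divisor $F$ centered at the maximal ideal has $A_D(F;\fra^\lambda)<0$. This suffices for either sign of $a$.

Otherwise $\Gamma=\frac jk\bZ$ for coprime positive integers $j$ and $k$, and $\sigma(w)=1-1/k$. By Theorem \ref{thm.comparison}(b), $w=\frac jk\ord_F$ for a divisor $F$, and \eqref{eq.final} becomes
\[
j\,A_D(F;\fra^\lambda)\le1-k(1-a)\le a .
\]
Since $j\geq1$, the conclusion follows.
\end{proof}

\begin{corollary}\label{cor.mld}
Let $x\in D$ have positive residue characteristic and codimension at least two in $X$, and let $x'\in\DN$ lie over $x$. Then
\[
\min\{1,\mld_x(X,D+\Delta,\fra^\lambda)\}=\min\{1,\mld_{x'}(\DN,\Theta,(\fra\cO_{\DN})^\lambda)\}.
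\]
\end{corollary}

\begin{proof}
Lemma \ref{lem.adjunction} gives the inequality $\le$. Theorem \ref{thm.main}, applied to the divisors centered at $x$, gives the reverse inequality.
\end{proof}

\begin{corollary}\label{cor.plt}
The pair $(X,D+\Delta)$ is PLT along $D$ if and only if $(\DN,\Theta)$ is KLT. If the closed points of $D$ have positive residue characteristic, then $(X,D+\Delta)$ is log canonical along $D$ if and only if $(\DN,\Theta)$ is log canonical.
\end{corollary}

\begin{proof}
Both forward implications follow from Lemma \ref{lem.adjunction}.

Suppose that $(\DN,\Theta)$ is KLT, and that $E\ne D$ has $A_X(E)\le0$ and center meeting $D$. Let $x$ be a generic point of the intersection. If $x$ has positive residue characteristic, Theorem \ref{thm.main} gives a contradiction.

If $x$ has residue characteristic zero, the classical argument applies, and we recall it. Replace $X$ by $\Spec\cO_{X,x}$. Take a projective log resolution $\pi\colon Y\to X$ on which the strict transform $D_Y$ is regular \cite{Tem08}, and write $K_Y+D_Y+\Delta_Y=\pi^*(K_X+D+\Delta)$. Kawamata--Viehweg vanishing for excellent $\bQ$-schemes \cite{Mur25} gives $R^1\pi_*\cO_Y(\lceil-\Delta_Y\rceil-D_Y)=0$. So the ideal $\pi_*\cO_Y(\lceil-\Delta_Y\rceil)\subseteq\cO_X$ surjects onto $\pi_*\cO_{D_Y}(\lceil-\Delta_Y\rceil|_{D_Y})$. The latter contains $1$, because $(\DN,\Theta)$ is KLT. Hence the ideal contains a unit, and all coefficients of $\Delta_Y$ are less than $1$. This contradicts $A_X(E)\le0$.

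For the second statement, suppose that $A_X(E)<0$ and that the center of $E$ contains a closed point $x\in D$. If the center is not $x$, replace $E$ by the divisor $E_\ell$ of Lemma \ref{lem.composite}, whose log discrepancy is negative for $\ell\gg0$. Theorem \ref{thm.main} then shows that $(\DN,\Theta)$ is not log canonical.
\end{proof}

\begin{corollary}\label{cor.homeo}
If $(\DN,\Theta)$ is KLT, then $\DN\to D$ is a universal homeomorphism.
\end{corollary}

\begin{proof}
We must show that $D$ is geometrically unibranch. If it is not, there is a connected affine \'etale $X'\to X$ on which the preimage of $D$ has two components $D_1$ and $D_2$ that meet. Regard all components other than $D_1$ as part of the boundary. A divisor over $D_1^{\mathrm N}$ restricts to a divisor over $\DN$ with the same log discrepancy, so the induced pair on $D_1^{\mathrm N}$ is KLT. By Corollary \ref{cor.plt}, the pair on $X'$ is PLT along $D_1$. But $D_2$ meets $D_1$ and has log discrepancy $0$, a contradiction.
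\end{proof}

\begin{corollary}\label{cor.total}
Suppose that $X$ is of finite type over $\bZ$ or over an excellent DVR of mixed characteristic, and that $\dim D\ge1$. Then
\[
\inf_F A_D(F)=\inf_E A_X(E),
\]
where $F$ runs over all divisors over $\DN$, and $E$ runs over the exceptional divisors over $X$ whose centers meet $D$. A negative infimum is read as $-\infty$.
\end{corollary}

\begin{proof}
Lemma \ref{lem.adjunction} gives the inequality $\ge$. Since $\Theta\ge0$, the left side is at most $1$. So for the reverse inequality we need only consider $E$ with $A_X(E)<1$. Let $x$ be a generic point of the intersection of its center with $D$. If $x$ has positive residue characteristic, apply Theorem \ref{thm.main}. Otherwise $x$ lies on the generic fiber, and we apply the same formula in characteristic zero \cite[Corollary 1.4.5]{BCHM}, \cite[Theorem 4.9]{Kol13}.
\end{proof}

\end{document}
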